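\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The sharp threshold for 2D anisotropic Navier--Stokes]{The sharp regularity threshold for the 2D Navier--Stokes equations with anisotropic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Navier--Stokes equations with horizontal viscosity only, for initial data with $s$ vertical derivatives in $L^2$. For $1/2<s<1$ we prove global well-posedness in $\tilde H^{0,s}$, with uniqueness among all finite energy weak solutions. On $\R^2$ the exponent $1/2$ is sharp. Norm inflation occurs at $s=1/2$, and for every $s<1/2$ the unforced system has uncountably many finite energy solutions with the same bounded, compactly supported datum in $H^s$. We also obtain global weak solutions for all data in $L^2\cap L^\infty$.
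\end{abstract}

\maketitle

\section{Introduction}

In two space dimensions the classical Navier--Stokes system
\[
\partial_tU+U\cdot\nabla U-\nu\Delta U=-\nabla p,\qquad \dive U=0,
\]
has exactly one global finite energy solution for each solenoidal datum in $L^2$. Geophysical models replace $\nu\Delta$ by an operator whose vertical coefficient is far smaller than its horizontal one, see \cite{Ped}. When the vertical coefficient is dropped, the velocity $U=(u,v)$, a function of $t\ge0$ and $(x,y)\in\Omega$ with $\Omega=\R^2$ or $\T^2$, solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_tU+U\cdot\nabla U-\partial_x^2U=-\nabla p,\\
&\dive U=0,\\
&U|_{t=0}=U_0.
\end{aligned}\right.
\end{equation}
The energy now controls every first derivative of $U$ except $u_y$.

Liang, Zhang and Zhu \cite[Theorem 3.1]{LZZ} proved that \eqref{NS} is globally well posed in $\tilde H^{0,1}$, that is, when $U_0$ and $\partial_yU_0$ belong to $L^2$. Cao and Guo \cite{CG} treated a channel under the same assumption, and Zhou and Wu \cite{ZW} treated $H^1$ data. Demmel and Wiedemann \cite{DW} recently showed that all finite energy solutions on $\R^2$ satisfy the energy equality, and that a solution with $u_y\in L^2_tL^2$ is unique among them; see \cite{Liang,TW} for related results. They point out that neither existence nor uniqueness is known for data in $L^2$. In three dimensions, slightly more than half a vertical derivative gives local solutions, and global ones for small data \cite{CDGG,If,Pa}.

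Our aim is to find how much vertical regularity \eqref{NS} really needs. The answer, for $0\le s<1$ and $T>0$, is that \emph{the solution map extends continuously from smooth data to a map $\tilde H^{0,s}(\R^2)\to C([0,T];H^{0,s})$ if and only if $s>1/2$}. Section \ref{S2} fixes the notation, Section \ref{S3} contains the positive results, and Section \ref{S4} the negative ones.

\textbf{Main results for the well-posed case}: On $\R^2$ and $\T^2$, data of any size in $\tilde H^{0,s}$, $1/2<s<1$, generate a global solution, which is the only finite energy solution with that datum (Theorem \ref{wp}). For existence no derivative is needed if the datum is bounded (Theorem \ref{comp}). Both results rest on the bound $\|u\|_{L^q}\le C\sqrt q$ and an estimate for vertical increments. The use of the growth of $L^q$ norms with a logarithmic Gronwall argument comes from Cao and Wu \cite{CW}, see also \cite{LT}. Our compactness proof combines Yudovich's argument \cite{Yu} with increment kernels in the spirit of \cite{BJ}. For uniqueness we couple the relative energy with a norm of negative vertical order; such a norm was used by Iftimie \cite{If} to compare two regular solutions.

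\textbf{Main results for the ill-posed case}: On $\R^2$, uniqueness fails in $L^\infty\cap H^s$ for every $s<1/2$ (Theorem \ref{nonu}). In particular the uniqueness question of \cite{DW} has a negative answer. At $s=1/2$ there is norm inflation (Theorem \ref{infl}).

The idea behind Theorem \ref{nonu} is the following. An oscillation of $u$ with vertical frequency $N$ is quickly dissipated once the fluid undergoes an $x$-dependent vertical displacement much larger than $1/N$. Its disappearance changes the momentum flux by its energy, about $N^{-2s}$, and displaces the neighbouring fluid accordingly. If $s<1/2$, this suffices to destroy an oscillation of lower frequency. We stack infinitely many oscillating layers so that the chain reaction may, but need not, arrive from infinite frequency. A cascade from infinite frequency also drives the non-uniqueness found by Coiculescu and Palasek \cite{CP} for the classical system with critical data. For Leray--Hopf solutions of the classical 3D system see \cite{ABC,HWY,HQSZ}. Our proof does not use these works.

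We do not settle existence for arbitrary unbounded data in $L^2$, or uniqueness at $s=1/2$. The counterexamples are given on $\R^2$ only, and we do not treat the stochastic system of \cite{LZZ}.

\section{Preliminaries}\label{S2}

\subsection{Function spaces}
We write $\|\cdot\|_q$ for the $L^q$ norm in space. The space $H^{\sigma,s}$ has the norm
\[
\|f\|_{\sigma,s}^2=\int\langle\xi_1\rangle^{2\sigma}\langle\xi_2\rangle^{2s}|\hat f(\xi)|^2\,d\xi,\qquad\langle\xi\rangle=(1+\xi^2)^{1/2},
\]
where frequency integrals are sums on the torus. Its divergence free vector fields form $\tilde H^{\sigma,s}$, and $H=\tilde H^{0,0}$. We put $H^\infty=\bigcap_kH^k$.

The one-dimensional Agmon inequality and the relation $v_y=-u_x$ give
\begin{equation}\label{agmon}
\|f\|_{L^2_yL^\infty_x}^2\le C\|f\|_2\|f\|_{1,0},\qquad
\|v\|_{L^\infty_yL^2_x}^2\le C\|U\|_2\|U\|_{1,0}
\end{equation}
for $U=(u,v)\in\tilde H^{1,0}$. For $f$ depending on one variable and $p$ on two, we have
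\begin{equation}\label{half}
\|f^2\|_{\dot H^{1/2}}\le C\|f\|_\infty\|f\|_{\dot H^{1/2}}\le C\|f\|_2\|f\|_{H^1},\qquad
\sup_y\|p(\cdot,y)\|_{\dot H^{1/2}}\le C\|\nabla p\|_2 .
\end{equation}
We use the one-dimensional Sobolev product law in the form
\begin{equation}\label{tri}
\cT(f,g,h):=\iint|\hat f(\xi-\xi')|\,|\hat g(\xi')|\,|\hat h(\xi)|\,d\xi\,d\xi'\le C\|f\|_{H^{s_1}}\|g\|_{H^{s_2}}\|h\|_{H^{s_3}},
\end{equation}
valid if $s_1+s_2+s_3>1/2$ and $s_i+s_j\ge0$ for $i\ne j$.

\subsection{Smooth and weak solutions}
A solenoidal datum in $H^\infty$ generates a unique solution in $C([0,\infty);H^\infty)$, which depends continuously on the datum. The proof is that for the 2D Euler equations \cite{BCD}, since the vorticity obeys the maximum principle. We call these solutions \emph{smooth}. They satisfy the energy equality and, by \cite[Lemma 3.2]{LZZ},
\begin{equation}\label{H01}
\sup_{t\le T}\|U(t)\|_{0,1}\le C(T,\|U_0\|_2)\,\|U_0\|_{0,1}.
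\end{equation}

\begin{defi}[Weak solution]
A weak solution of \eqref{NS} is a weakly continuous map $U:[0,\infty)\to H$ such that
\begin{itemize}
\item[(i)] $U(0)=U_0$ and $U_x\in L^2(\R^+\times\Omega)$;
\item[(ii)] $\iint\bigl(U\cdot\varphi_t+U\otimes U:\nabla\varphi-U_x\cdot\varphi_x\bigr)=0$ for all solenoidal $\varphi\in C_c^\infty((0,\infty)\times\Omega)$;
\item[(iii)] $\|U(t)\|_2^2+2\int_0^t\|U_x\|_2^2\le\|U_0\|_2^2$ for all $t\ge0$.
\end{itemize}
\end{defi}
On $\R^2$, condition (iii) holds automatically, with equality \cite{DW}.

\section{The Well-posed Case}\label{S3}

In this section $\Omega=\R^2$ or $\T^2$.

\begin{thm}\label{wp}
Let $1/2<s<1$ and $U_0\in\tilde H^{0,s}$. Then \eqref{NS} has exactly one weak solution $U$. For every $T>0$ it lies in $C([0,T];H^{0,s})\cap L^2(0,T;H^{1,s})$, and $U_0\mapsto U$ is continuous from $\tilde H^{0,s}$ to $C([0,T];H^{0,s})$.
\end{thm}

\begin{thm}\label{comp}
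Let $U^m$ be smooth solutions whose data are bounded in $L^\infty$ and converge in $L^2$ to $U_0$. Then a subsequence converges in $L^2_{\rm loc}([0,\infty)\times\Omega)$ to a weak solution with datum $U_0$. In particular every $U_0\in H\cap L^\infty$ has a global weak solution.
\end{thm}

\begin{lem}\label{L4}
Let $U$ be a smooth solution and $Z=\||U||U_x|\|_2$. Then $\|\nabla p\|_2\le2Z$ and
\begin{equation}\label{L4eq}
\frac d{dt}\|U\|_4^4+Z^2\le C\bigl(1+\|U\|_2^2\|U\|_{1,0}^2\bigr)\|U\|_4^4 .
\end{equation}
Hence $\sup_{t\le T}\|U\|_4^4+\int_0^T\|\nabla p\|_2^2\le C(T,\|U_0\|_2)\|U_0\|_4^4$.
\end{lem}

\begin{proof}
The first bound follows from $-\Delta p=2\dive(uU_x)$. Put $\beta=\|U\|_2\|U\|_{1,0}$. We have $\|p\|_2\le C\beta$, an estimate of \cite{DW} whose proof we recall. In
\[
-\Delta p=\partial_x^2(u^2)+2\partial_x\partial_y(uv)+\partial_y^2(v^2)
\]
the functions $uv$ and $v^2$ are bounded in $L^2$ by $C\beta$, thanks to \eqref{agmon}. Since $\int\xi_1^4|\xi|^{-4}d\xi_2\le C|\xi_1|$, the contribution of $u^2$ is at most $C\|u^2\|_{L^1_y\dot H^{1/2}_x}$, which is at most $C\beta$ by \eqref{half}.

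Let $M=\|U\|_4^2$ and test \eqref{NS} with $|U|^2U$. We integrate by parts in the term containing $p_x$, but not in the one containing $p_y$. By \eqref{agmon} and $\|p\|_4^2\le C\|p\|_2\|\nabla p\|_2$,
\begin{align*}
\frac14\frac d{dt}M^2+Z^2&\le3\|p\|_4\|U\|_4Z+\|p_y\|_2\|v\|_{L^\infty_yL^2_x}\||U|^2\|_{L^2_yL^\infty_x}\\
&\le C\beta^{1/2}M^{1/2}(Z+M)^{3/2}.
\end{align*}
Young's inequality gives \eqref{L4eq}, and Gronwall's lemma gives the rest.
\end{proof}

\begin{lem}\label{Lq}
If $U$ is a smooth solution with $\|U_0\|_2+\|U_0\|_\infty\le L$, then $\|u(t)\|_q\le C(L,T)\sqrt q$ for $t\le T$ and $2\le q<\infty$.
\end{lem}

\begin{proof}
For $\lambda\ge1$ let $f=(e^{\lambda(u-L)}-1)_+$, so that $f(0)=0$. Testing the equation for $u$ with $\lambda f(1+f)$ and using \eqref{half}, we get
\[
\frac12\frac d{dt}\|f\|_2^2+\|f_x\|_2^2\le-\lambda\int p_x(f+f^2)\le C\lambda\|\nabla p\|_2\|f\|_2(1+\|f\|_{1,0}).
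\]
Thus $\frac d{dt}\|f\|_2^2\le C(1+\lambda^2\|\nabla p\|_2^2)(1+\|f\|_2^2)$, and Lemma \ref{L4} gives $\|f\|_2^2\le e^{C_0\lambda^2}$ with $C_0=C_0(L,T)\ge1$. Taking $\lambda=\mu/C_0$ we obtain $|\{u>L+\mu\}|\le4e^{-\mu^2/C_0}$ for $\mu\ge C_0$. The same holds for $-u$. Together with $\|u\|_2\le L$ this proves the lemma.
\end{proof}

Write $U^z=U(t,x,y+z)$ and $\delta_zU=U^z-U$. Let $K\in C^1(\R\setminus\{0\})$ be positive, with $|zK'|\le4K$ and $\int K\min(1,z^2)\,dz<\infty$, and set $E_K(U)=\int_\R K(z)\|\delta_zU\|_2^2\,dz$.

\begin{lem}\label{incr}
Every smooth solution satisfies
\[
\frac d{dt}E_K(U)+E_K(U_x)\le C(1+\|U_x\|_2^2)E_K(U)+C\int K(z)\|b_z\,\delta_zU\|_2^2\,dz,
\]
where $C$ is independent of $K$, and $\|b_z\|_q\le2\|u\|_q$ for $2\le q\le\infty$.
\end{lem}

\begin{proof}
Since $U^z_y=\partial_z\delta_zU$, the equation for $\delta_zU$ gives
\[
\frac12\frac d{dt}\|\delta_zU\|_2^2+\|\delta_zU_x\|_2^2=-\int v^z_x\,\delta_zu\,\delta_zv-\int u^z_x(\delta_zu)^2-\frac12\int\delta_zv\,\partial_z|\delta_zU|^2 .
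\]
By \eqref{agmon} the first term is at most $C\|U_x\|_2\|\delta_zU\|_2\|\delta_zU\|_{1,0}$. Multiply by $K$ and integrate the last term by parts in $z$. There are no boundary terms, because $|z|^3K\to0$ at $0$ and $K\to0$ at infinity. Incompressibility gives
\[
\partial_z(K\delta_zv)=-K\,\partial_x\Bigl(u^z+\frac{K'}K\int_0^zu^{z'}dz'\Bigr).
\]
After an integration by parts in $x$, the last two terms are therefore bounded by
\[
C\int K\int b_z|\delta_zU||\delta_zU_x|,\qquad b_z=|u^z|+\Bigl|\frac1z\int_0^zu^{z'}dz'\Bigr|.
\]
Young's inequality ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Fix $T$ and take $K=\pi^{-1}h/(h^2+z^2)$. Then $\int K=1$ and
\[
E:=E_K(U^m)=2\int(1-e^{-h|\xi_2|})|\hat U^m|^2\,d\xi.
\]
For $q\ge2$, H\"older's inequality and Lemmas \ref{L4} and \ref{Lq} give
\[
\|b_z\delta_zU^m\|_2^2\le\|b_z\|_{2q}^2\|\delta_zU^m\|_2^{2-4/q}\|\delta_zU^m\|_4^{4/q}\le Cq\|\delta_zU^m\|_2^{2-4/q}.
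\]
Apply Lemma \ref{incr} and Jensen's inequality, and choose $q=\log(e^2+1/E)$. We find
\[
E'\le C(1+\|U^m_x\|_2^2)\,E\log(e^2+1/E).
\]
As $h\to0$, $E(0)$ tends to $0$ uniformly in $m$. By Osgood's lemma so does $\sup_{t\le T}E(t)$. Hence the part of $U^m$ with $|\xi_2|>N$ tends to $0$ in $L^\infty(0,T;L^2)$ as $N\to\infty$, uniformly in $m$. For fixed $N$ the remaining part is bounded in $L^2H^1$, with time derivative bounded in $L^2H^{-1}$. By the Aubin--Lions lemma a subsequence of $U^m$ converges in $L^2_{\rm loc}$, and weakly in $L^2$ at each time. Its limit satisfies (i)--(iii). For the last assertion, mollify $U_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wp}] Fix $T$. Constants may depend on $s$, $T$ and a bound for $\|U_0\|_{0,s}$.

(1) A priori estimates. Let $U$ be smooth and $K=|z|^{-1-2s}$. The quantities $X=\|U\|_2^2+E_K(U)$ and $Y=X+\|U_x\|_2^2+E_K(U_x)$ are equivalent to $\|U\|_{0,s}^2$ and $\|U\|_{1,s}^2$. By Lemma \ref{incr},
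\begin{equation}\label{XY}
X'+Y\le C(1+\|U_x\|_2^2+\|u\|_\infty^2)X .
\end{equation}
Since $\|U\|_\infty^2\le C(XY)^{1/2}$, we have $X'+Y/2\le C(1+\|U_x\|_2^2)X+CX^3$. This bounds $X$ and $\int Y$ up to a time $T_0$ depending only on $s$ and the bound for $\|U_0\|_{0,s}$. In particular $\|U(t_0)\|_\infty\le C$ for some $t_0\le T_0$, and Lemma \ref{Lq} applies from $t_0$ on.

For $0<\sigma<s-1/2$ the space $H^{1,s}$ embeds in $C^\sigma$. Averaging over discs of radius $\rho\le1$ gives
\[
\|u\|_\infty\le C\rho^{-2/q}\sqrt q+C\rho^\sigma Y^{1/2},\qquad t_0\le t\le T.
\]
With $\rho^\sigma=(e+Y)^{-1/2}$ and $q=2\log(e+Y)$ this reads $\|u\|_\infty^2\le C\log(e+Y)$. Now $CX\log(e+Y)\le Y/2+C'(e+X)\log(e+X)$, so \eqref{XY} yields
\begin{equation}\label{apriori}
\sup_{t\le T}\|U\|_{0,s}^2+\int_0^T\bigl(\|U\|_{1,s}^2+\|U\|_\infty^2\bigr)\,dt\le C .
\end{equation}
Lemma \ref{incr} with $K_h=|z|^{-1-2s}h/(h+|z|)$ then gives
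\begin{equation}\label{tail}
\sup_{t\le T}\int_{|\xi_2|>1/h}|\xi_2|^{2s}|\hat U(t)|^2\,d\xi\le CE_{K_h}(U_0).
\end{equation}

(2) Stability. Let $U_0\in\tilde H^{0,s}$. Choose $M_N$ so that the part of $U_0$ with $|\xi_1|>M_N$ has $L^2$ norm at most $N^{-2s}$. Let $U^N$ be the smooth solution whose datum is the part of $U_0$ with $|\xi_1|\le M_N$ and $|\xi_2|\le N$. We claim that, for large $N$, every weak solution $\tilde U$ with $\|\tilde U(0)-U_0\|_2\le N^{-2s}$ satisfies
\begin{equation}\label{stab}
\sup_{t\le T}\|\tilde U-U^N\|_2\le CN^{-s}.
\end{equation}
Put $W=(W^1,W^2)=\tilde U-U^N$, $a_i=\|W\|_{i,0}$, $b_i=\|W\|_{i,-s}$, $c=\|U^N\|_{1,s}$ and
\[
A(t)^2=\sup_{[0,t]}a_0^2+\int_0^ta_1^2,\qquad B(t)^2=\sup_{[0,t]}b_0^2+\int_0^tb_1^2 .
\]
Then $a_0(0)\le CN^{-s}$ and $b_0(0)\le CN^{-2s}$. Moreover $\int_0^Tc^2\le C$ by \eqref{apriori}, and $\|U^N_y\|_2\le CN^{1-s}$ by \eqref{H01}.

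As $U^N$ is smooth, (ii) and (iii) give the usual relative energy inequality
\[
a_0(t)^2+2\int_0^t\|W_x\|_2^2\le a_0(0)^2-2\int_0^t\!\!\int(W^1U^N_x+W^2U^N_y)\cdot W .
\]
The first product contributes at most $C\int ca_0a_1$. Incompressibility gives $\|W^2\|_{0,1-s}\le b_1$ and $\|W^2\|_{0,1}\le a_1$. By interpolation $\|W^2\|_{L^\infty_yL^2_x}\le Cb_1^\vartheta a_1^{1-\vartheta}$ with $\vartheta=1/(2s)$. So the second product contributes at most $CN^{1-s}B^\vartheta A^{2-\vartheta}$. Since $2(1-s)/\vartheta\le1$, the inequalities of Gronwall and Young give
\begin{equation}\label{AB1}
A^2\le C(N^{-2s}+NB^2).
\end{equation}

By \eqref{agmon}, $\tilde v\tilde U\in L^2_tL^2$ and $\tilde u\tilde U\in L^2_tL^1_yL^2_x$. Hence $W_t\in L^2H^{-1,-1}\subset L^2H^{-1,-2s}$, while $W\in L^2H^{1,0}$. By the Lions--Magenes lemma $b_0$ is continuous and, with $\Psi=\langle\partial_y\rangle^{-2s}W$,
\[
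\frac12\frac d{dt}b_0^2+b_1^2-b_0^2=-\int\bigl(\tilde uW_x+\tilde vW_y+W^1U^N_x+W^2U^N_y\bigr)\cdot\Psi .
\]
For fixed $x$, write $\int\tilde vW_y\cdot\Psi\,dy$ in Fourier variables and symmetrize in the two copies of $W$. Since
\[
\bigl|\xi'\langle\xi\rangle^{-2s}-\xi\langle\xi'\rangle^{-2s}\bigr|\le C|\xi-\xi'|\bigl(\langle\xi\rangle^{-2s}+\langle\xi'\rangle^{-2s}\bigr),
\]
this integral is bounded by $C\cT(\tilde v_y,W,\Psi)=C\cT(\tilde u_x,W,\Psi)$. Now write $\tilde u=u^N+W^1$ and apply \eqref{tri} with the exponents
\begin{align*}
(s,-s,s)\quad&\text{to }\cT(U^N,W_x,\Psi)\text{ and }\cT(U^N_x,W,\Psi),\\
(1-s,s-1,s)\quad&\text{to }\cT(W^2,U^N_y,\Psi),\\
(0,0,s)\quad&\text{to }\cT(W,W_x,\Psi)\text{ and }\cT(W_x,W,\Psi).
\end{align*}
Integrate in $x$, using $H^1_x\subset L^\infty_x$. The first two lines give $Ccb_0b_1$ and the third gives $Ca_0a_1b_1$. Therefore $\frac d{dt}b_0^2+b_1^2\le C(1+c^2)b_0^2+Ca_0^2a_1^2$. With \eqref{AB1} we get
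\[
B\le C(N^{-2s}+A^2)\le C(N^{-2s}+NB^2).
\]
Since $B$ is continuous and $N^{1-2s}\to0$, this forces $B\le CN^{-2s}$ for large $N$. Then \eqref{AB1} gives \eqref{stab}.

(3) Existence, uniqueness and continuity. Take any smooth data converging to $U_0$ in $H^{0,s}$. The solutions form a Cauchy sequence in $C([0,T];L^2)$ by \eqref{stab}, and hence in $C([0,T];H^{0,s})$ by \eqref{tail}. The limit is a weak solution satisfying \eqref{apriori}. By \eqref{stab} there is no other. Since the approximating sequence was arbitrary, a diagonal argument gives continuity with respect to $U_0$.
\end{proof}

\section{The Ill-posed Case}\label{S4}

In this section $\Omega=\R^2$.

\subsection{Main theorems of the ill-posed case}

\begin{thm}[Non-uniqueness]\label{nonu}
Let $0\le s<1/2$. There is a compactly supported solenoidal field $U_0\in L^\infty\cap H^s$, smooth outside the origin and with arbitrarily small $H^s$ norm, which has the following property. For every $T_0>0$, system \eqref{NS} has uncountably many weak solutions with datum $U_0$ that are pairwise different on $[0,T_0]$. Each is an $L^2_{\rm loc}$ limit of smooth solutions whose data converge to $U_0$ in $H^s$.
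\end{thm}

\begin{thm}[Norm inflation]\label{infl}
For every $\eta>0$ there are a solenoidal $U_0\in C_c^\infty$ and a time $t\in(0,\eta)$ such that $\|U_0\|_{H^{1/2}}\le\eta$ and the smooth solution satisfies $\|U(t)\|_{0,1/2}\ge1/\eta$.
\end{thm}

All solutions below are \emph{symmetric}: $u$ is even and $v$ is odd in $y$. Smooth solutions inherit this from their data, and then $v=-\int_0^yu_x$.

\subsection{Energy estimates in thin strips}
Let $S_h=\R\times(0,h)$. For $f\in C_c^\infty(\R)$ let $a[f]$ be the solution of the Burgers equation $a_t+aa_x=a_{xx}$ with $a(0)=f$.

\begin{lem}\label{strip}
Let $U$ be a smooth symmetric solution, $a=a[f]$, and $|a_x|\le L$ on $[0,t]\times\R$. Put $\lambda=2e^{Lt}$, $\Pi=\|\nabla p\|_{L^2((0,t)\times\R^2)}$, $z=u-a$ and
\[
e(h)=\frac1h\Bigl(\sup_{[0,t]}\|z\|_{L^2(S_h)}^2+\int_0^t\|z_x\|_{L^2(S_h)}^2\Bigr),\qquad e_0(h)=\frac1h\|z(0)\|_{L^2(S_h)}^2 .
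\]
Then $e(h)\le C_\lambda\bigl[e_0(\lambda h)+t^{1/4}(e(\lambda h)+\Pi)^{3/2}\bigr]$, where $C_\lambda$ depends only on $\lambda$.
\end{lem}

\begin{proof}
We have $z_\tau+U\cdot\nabla z-z_{xx}=-a_xz-p_x$ and $v=-ya_x-\int_0^yz_x$. Let $\chi$ be smooth and nonincreasing on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Test on $\{y>0\}$ with $\zeta z$, where $\zeta=\chi(e^{L(\tau-t)}y/h)$. There is no flux through $y=0$, and
\[
\zeta_\tau+v\zeta_y=(L-a_x)y\zeta_y-\zeta_y\int_0^yz_x\le\frac Ch\Bigl|\int_0^yz_x\Bigr|\mathbf 1_{y<\lambda h}.
\]
Take norms of $z$ in $L^2(S_{\lambda h})$. The resulting term is at most $C_\lambda h^{-1/2}\|z\|^{3/2}\|z_x\|^{3/2}$. By \eqref{half}, the pressure term is at most $C_\lambda h^{1/2}\|\nabla p\|_2\|z\|^{1/2}\|z_x\|^{1/2}$. Their time integrals are bounded by $C_\lambda ht^{1/4}e(\lambda h)^{3/2}$ and $C_\lambda ht^{1/4}\Pi e(\lambda h)^{1/2}$. The term $a_xz$ costs a Gronwall factor $e^{2Lt}\le\lambda^2$.
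\end{proof}

\subsection{A reduced system}
Fix an integer $k\ge8$ with $k(1-2s)>1$. Let $\Lambda$ be large in terms of $k$, and put
\[
\theta=\Lambda^{-k},\qquad\gamma=\theta\Lambda^{-3},\qquad Q_T=(0,T)\times\R,\qquad Q^*=[1,2]\times[-1,1].
\]
We write $\|\cdot\|_{Q_T}$ for the norm of $L^2(Q_T)$, and $G_t$ for the heat kernel on $\R$. Define
\[
\cL f(t)=\int_0^t\partial_x^2G_{t-\tau}*f(\tau)\,d\tau,\qquad\cS f(t,x)=\theta f(\Lambda^2t,\Lambda x).
\]
At frequency $\xi$, the operator $\cL$ is a convolution in time whose kernel has $L^1(0,T)$ norm at most $\min(1,T\xi^2)$. Hence
\begin{equation}\label{Lbd}
\|\cL f\|_{Q_T}\le\min\bigl(\|f\|_{Q_T},\ T^{1/4}\|f\|_{L^2(0,T;\dot H^{1/2})},\ T\|f_{xx}\|_{Q_T}\bigr).
\end{equation}

Choose even functions $\phi^\pm\in C_c^\infty(\R)$ as follows. The function $\phi^+$ is supported in $(-4,4)$, takes values in $[0,1]$, and equals $\gamma$ on $[-1,1]$ and $1$ on $[2,3]$. The function $\phi^-$ vanishes on $[-4,4]$, takes values in $[0,\gamma^2]$, and has the same integral as $\phi^+$. Set
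\[
\phi_0=\phi^+-\phi^-,\qquad\phi(t)=G_t*\phi_0,\qquad\Phi(t)=G_t*|\phi_0|.
\]
Then $\|\phi_0\|_1\le16$ and $0\le\Phi^2-\phi^2\le4\gamma^2$. As $\phi_0$ is even with mean zero, it is the second derivative of a function in $C_c^\infty$.

The amplitude of an oscillation carried by a vertical velocity $V$ will solve
\begin{equation}\label{weq}
w_t-w_{xx}+igVw=0,\qquad w(0)=\mu\phi_0,
\end{equation}
where $g\ge1$, $\mu\in[0,1]$, and $V\in C([0,\infty);H^\infty(\R))$ is real. Kato's inequality and the energy identity give, whatever $g$ and $V$ are,
\begin{equation}\label{kato}
(\partial_t-\partial_x^2)|w|\le0,\qquad|w|\le\Phi\le1,\qquad\|w(t)\|_2^2+2\int_0^t\|w_x\|_2^2\le16 .
\end{equation}
Fix also a real $\alpha\in C_c^\infty(2,3)$ with $\int\alpha^2=1$.

\begin{defi}[Chain]\label{chain}
Let $g,T\ge1$, $\eta>0$, $\mu\in[0,1]$ and $n_0\le m$. For $n_0\le n\le m$ let $V_n(t,x,y)$ be real and continuous in $(t,y)\in[0,\infty)\times[2,3]$ with values in $H^\infty(\R)$. For each $y$ let $w_n$ solve the equation in \eqref{weq} with $V=V_n(y)$, with datum $\phi_0$ if $n<m$ and $\mu\phi_0$ if $n=m$. Put
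\[
d_n=\phi^2-|w_n|^2,\qquad F_n(y)=\int_2^y\alpha^2d_n\,dy'+\sum_{j=1}^{m-n}\cS^j\int_2^3\alpha^2d_{n+j}\,dy'.
\]
We call $(V_n)$ a chain if $\|V_n(y)+\cL F_n(y)\|_{Q_T}\le\eta$ for all $n$ and all $y\in[2,3]$.
\end{defi}

Here $d_n$ is the energy density missing from layer $n$, and layers with larger index lie below it. The next two lemmas show that $\mu$, which enters only the lowest layer, governs all the others, however large $m$ is.

\begin{lem}\label{burn}
If $\Lambda$ is large enough, there is $g\ge1$ such that every chain with this $g$, with $\mu=0$ and with $\eta\le1/g$ satisfies $d_n\ge\gamma^2$ on $Q^*$ for all $n$ and $y$.
\end{lem}

\begin{proof}
In this proof $c,c_0,C$ are absolute positive constants. Let $I=[\Lambda^{-2},2\Lambda^{-2}]$. For large $\Lambda$, the quantity $e^{-c\Lambda^2}$ is much smaller than $\gamma^2$. So the Gaussian decay of $G$ gives, for $t\in I$,
\begin{equation}\label{Phi}
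\frac\gamma2\le\Phi(t,x)\le2\gamma\ \text{ if }|x|\le\frac12,\qquad\Phi(\Lambda^{2j}t,\Lambda^jx)\le\gamma\ \text{ if }|x|\ge\frac14,\ j\ge1 .
\end{equation}
Also $\Phi\ge c$ on $Q^*$. Put $d_n^*=\Phi^2-|w_n|^2$, so that $0\le d^*_n\le\Phi^2$ and $|d_n-d_n^*|\le4\gamma^2$. Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\int\zeta=0$ and $\zeta''=1$ on $[-\frac14,\frac14]$. Consider the following statements, each understood for all $y\in[2,3]$:
\begin{align*}
&({\rm A}_n)\qquad\int\zeta''F_n\,dx\ge\gamma^2\quad\text{for all }t\in I,\\
&({\rm B}_n)\qquad\int_I\min_{|x|\le1/2}|w_n|\,dt\le\frac\gamma4|I|,\\
&({\rm C}_n)\qquad d_n^*\ge c_0\gamma/\Lambda\quad\text{on }Q^*.
\end{align*}
Statement $({\rm C}_m)$ holds because $w_m=0$, and $({\rm C}_n)$ implies $d_n\ge\gamma^2$ on $Q^*$. So it suffices to prove $({\rm C}_{n+1})\Rightarrow({\rm A}_n)\Rightarrow({\rm B}_n)\Rightarrow({\rm C}_n)$ for $n<m$.

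\emph{Step 1: $({\rm B}_n)$ implies $({\rm C}_n)$.} By \eqref{kato}, $\varrho=\Phi-|w_n|$ solves $\varrho_t-\varrho_{xx}=\nu$ with $\varrho(0)=0$, where $\nu$ is a nonnegative measure of mass at most $16$. Let $\nu_0=\nu([0,2\Lambda^{-2}]\times[-1,1])$. From $({\rm B}_n)$, \eqref{Phi} and Duhamel's formula,
\[
\frac\gamma4\Lambda^{-2}\le\int_I\max_{|x|\le1/2}\varrho\,dt\le C\Lambda^{-1}\nu_0+Ce^{-c\Lambda^2}.
\]
So $\nu_0\ge c\gamma/\Lambda$. On $Q^*$, Duhamel's formula gives $\varrho\ge c\nu_0$, and $d_n^*\ge\Phi\varrho$. This proves $({\rm C}_n)$ and fixes $c_0$.

\emph{Step 2: $({\rm C}_{n+1})$ implies $({\rm A}_n)$.} Let $t\in I$. Replacing each $d_{n+j}$ by $d^*_{n+j}$ changes $\int\zeta''F_n$ by at most $C\gamma^2$. By \eqref{Phi}, the term containing $d_n^*$ is at most $C\gamma^2$ in absolute value, and so is the contribution of $|x|\ge1/4$ to the sum over $j$. On $|x|\le1/4$ all terms of the sum are nonnegative. Keeping only $j=1$ and $|x|\le1/\Lambda$, we get
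\[
\int\zeta''F_n\,dx\ge\theta\cdot\frac2\Lambda\cdot\frac{c_0\gamma}\Lambda-C\gamma^2=(2c_0\Lambda-C)\gamma^2\ge\gamma^2 .
\]
We now fix $\Lambda$, and with it $\phi_0$.

\emph{Step 3: $({\rm A}_n)$ implies $({\rm B}_n)$ if $g$ is large.} Let $T'<\infty$. For all solutions of \eqref{weq}, the functions $|w|^2$ are bounded in $L^2(0,T';H^1)$ and dominated by $\Phi^2$, and $\partial_t|w|^2=\partial_x^2|w|^2-2|w_x|^2$ is bounded in $L^1(0,T';H^{-1})$. By the Aubin--Lions--Simon lemma they form a precompact subset of $L^2(Q_{T'})$. Its closed convex hull is compact, and the $j$-th term of $F_n$ is $O(\theta^j)$ in $L^2(Q_1)$. Hence the functions $F_n(y)$ of all chains lie in a single compact subset of $L^2(Q_1)$.

Suppose that the implication fails along a sequence $g_l\to\infty$, and let $w^l,V^l,F^l$ be the corresponding functions of $(t,x)$. After extraction, $F^l\to F$ and $|w^l|^2\to P$ in $L^2(Q_1)$. Since $\eta\le1/g_l$, also $V^l\to V=-\cL F$ in $L^2(Q_1)$. The limit $F$ satisfies $({\rm A}_n)$ for a.e.\ $t\in I$. By interpolation $|w^l|^2\to P$ in $L^2_tL^\infty_x$, and $P(t,\cdot)$ is continuous for a.e.\ $t$.

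The function $W^l(t,x,x')=w^l(t,x)\overline{w^l(t,x')}$ is bounded by $1$ and solves
\[
(\partial_t-\partial_x^2-\partial_{x'}^2)W^l=-ig_l\bigl(V^l(t,x)-V^l(t,x')\bigr)W^l .
\]
Dividing by $g_l$, we see that a weak-star limit $W$ satisfies $(V(t,x)-V(t,x'))W=0$ a.e. On the other hand,
\[
2\re W^l\ge|w^l(t,x)|^2-|w^l(t,x)-w^l(t,x')|^2\ge|w^l(t,x)|^2-|x-x'|\,\|w^l_x(t)\|_2^2 .
\]
Let $\kappa(t)$ be the density of the absolutely continuous part of a weak limit of the measures $\|w_x^l\|_2^2\,dt$. Then $2\re W\ge P(t,x)-|x-x'|\kappa(t)$ a.e.

Let $E=\{t\in I:\min_{|x|\le1/2}P(t,x)>0\}$. For a.e.\ $t\in E$, the function $W$ is nonzero at almost all sufficiently close pairs $x,x'\in[-\frac12,\frac12]$. So $V(t,\cdot)$ is constant on that interval, and $\int\zeta V\,dx=\int\zeta''V\,dx=0$. The function $t\mapsto\int\zeta V\,dx$ is absolutely continuous, with derivative $\int\zeta''(V-F)\,dx$. This derivative is at most $-\gamma^2$ a.e.\ on $E$, but it vanishes a.e.\ on the zero set of the function. Therefore $|E|=0$. It follows that $\int_I\min_{|x|\le1/2}|w^l|\,dt\to0$, a contradiction.
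\end{proof}

\begin{lem}\label{quiet}
Let $\Lambda$, $\phi_0$ and $g$ be fixed. If $T$ is large enough, every chain with $\mu=1$ and $\eta\le T^{-2}/4$ satisfies $\int_{Q^*}|d_n|\le\gamma^2$ for all $n$ and $y$.
\end{lem}

\begin{proof}
Let $T\ge g^4$, and let $w$ solve \eqref{weq} with $\mu=1$ and $\|V\|_{Q_T}\le\sigma:=T^{-2}$. Put $\tilde w=w-\phi$ and $d=\phi^2-|w|^2=-2\phi\re\tilde w-|\tilde w|^2$. Duhamel's formula and $\|G\|_{Q_T}\le CT^{1/4}$ give, for $t\le T$,
\[
\|\tilde w\|_2\le gT^{1/2}\sigma,\qquad\|\tilde w\|_\infty\le CgT^{1/4}\sigma .
\]
Because $\phi$ is real, $(\partial_t-\partial_x^2)\re\tilde w=gV\im\tilde w$. The right side has norm at most $g^2T^{1/2}\sigma^2$ in $L^2_tL^1_x$. So $\|\re\tilde w\|_2$ and $\|d\|_2$ are at most $Cg^2T^{3/4}\sigma^2$ for $t\le T$. For $t\ge T$ the $L^4$ norms of $w$ and $\phi$ are nonincreasing, whence $\|d(t)\|_2\le\|d(T)\|_2+2\|\phi(T)\|_4^2$. Since $\|\phi(T)\|_4\le C\|G_T''\|_4\le CT^{-11/8}$, we obtain
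\begin{equation}\label{dsmall}
\sup_{t\ge0}\|d(t)\|_2\le CT^{-11/4},
\end{equation}
with $C$ depending only on $\phi_0$.

Suppose that $\|V_{n'}(y')\|_{Q_T}\le\sigma$ whenever $n'>n$, or $n'=n$ and $y'<y$. Then \eqref{Lbd} and \eqref{dsmall} give $\|V_n(y)\|_{Q_T}\le\eta+CT^{-9/4}\le\sigma/2$ for large $T$. By downward induction on $n$ and continuity in $y$, the bound $\|V_n(y)\|_{Q_T}\le\sigma$ holds throughout. So \eqref{dsmall} holds for every $d_n$, and the lemma follows.
\end{proof}

We fix $\Lambda,\phi_0,g$ by Lemma \ref{burn}, then $T\ge2$ by Lemma \ref{quiet}, and set $\eta=\min(1/g,T^{-2}/4)$.

\subsection{The initial data and a priori estimates}
We first complete $\phi^2$ to a momentum flux that is nearly independent of $x$, so that an intact layer does not disturb its neighbours.

\begin{lem}\label{flat}
There are finitely many real solutions $\phi^1,\dots,\phi^J$ of the heat equation, with data in $C_c^\infty(\R)$, such that $B=\phi\cdot\phi+\sum_{j=1}^J(\phi^j)^2$ satisfies $\|B_{xx}\|_{Q_\infty}\le\eta/(4T)$.
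\end{lem}

To keep indices apart from powers, we write $\varphi_j$ for these functions from now on; $\phi^2$ always denotes the square of $\phi$.

\begin{proof}
Take $0\le\chi\in C_c^\infty(\R)$ with $\chi(0)=1$. The finite sum $B=\sum_{l\in\mathbb Z}\chi(l/R^2)\phi(t,x-l/R)^2$ has the required form. We have $B_{xx}=\sum_lf(l/R)$, where $f(z)=\chi(z/R)(\phi^2)_{xx}(\cdot,\cdot-z)$ takes values in $L^2(Q_\infty)$ and $\int\|f'''\|_{Q_\infty}dz\le CR$. By Poisson summation, $B_{xx}=R\int f\,dz+O(R^{-1})$. Finally $R\int f\,dz=R^{-1}\chi''(\cdot/R)*\phi^2$ is $O(R^{-1/2})$ in $L^2(Q_\infty)$, because $\|\phi(t)\|_2^2\le C(1+t)^{-5/2}$. Take $R$ large.
\end{proof}

Let $r_n=\Lambda^{-n}$ and $h_n=\theta^n=r_n^k$. Layer $n$ uses the frequencies $N_0=gr_n^{-2}$ and $N_j=jr_n^{-3/2}$, $1\le j\le J$. For $y\ge0$ put
\[
\psi_n^\mu(x,y)=\sqrt2\,\alpha(y)\Bigl[\mu\phi_0(x)\frac{\sin N_0y}{N_0}+\sum_{j=1}^J\varphi_j(0,x)\frac{\sin N_jy}{N_j}\Bigr],
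\]
and extend $\psi_n^\mu$ oddly in $y$. Define
\begin{gather*}
\cU_n^\mu=(\partial_y,-\partial_x)\bigl[h_n\psi_n^\mu(x/r_n,y/h_n)\bigr],\\
U_0=\sum_{n\ge n_0}\cU_n^1,\qquad U_0^{m,\mu}=\sum_{n=n_0}^{m-1}\cU_n^1+\cU_m^\mu .
\end{gather*}
Only $n_0$ remains to be chosen. Until the end of the proof of Theorem \ref{nonu}, constants may depend on the objects fixed so far, but not on $n_0,n,m,\mu$.

The layers have disjoint supports, contained in $\{|x|\le Cr_n,\ 2h_n<|y|<3h_n\}$, and
\[
|\cU_n^\mu|+r_n|\partial_x\cU_n^\mu|+r_n^2h_n|\partial_y\cU_n^\mu|\le C .
\]
Thus $\|\cU_n^\mu\|_{H^s}\le C(r_nh_n)^{1/2}(r_n^2h_n)^{-s}\le Cr_n^{(k(1-2s)-1)/2}$, which is summable. So $U_0$ has the regularity and smallness stated in Theorem \ref{nonu} once $n_0$ is large. The fields $U_0^{m,\mu}$ are bounded in $L^\infty$ and converge to $U_0$ in $H^s$, uniformly in $\mu$. Since $k\ge8$,
\begin{equation}\label{small}
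\|U_0^{m,\mu}\|_{1,0}+\|U_0^{m,\mu}\|_4+\|y\partial_yU_0^{m,\mu}\|_4\le C\delta,\qquad\delta:=r_{n_0}^{1/4}.
\end{equation}

Let $U=U^{m,\mu}$ be the smooth solution with datum $U_0^{m,\mu}$. For $n\ge n_0$ put
\[
(u_n,v_n,p_n)(t,x,y)=\Bigl(u,\frac{r_n}{h_n}v,p\Bigr)(r_n^2t,r_nx,h_ny).
\]
With $\eps=r_n$, these functions solve
\begin{equation}\label{scaled}
\partial_tu_n-\partial_x^2u_n+\eps\bigl[\partial_x(u_n^2+p_n)+\partial_y(u_nv_n)\bigr]=0,\qquad v_n=-\int_0^y\partial_xu_n .
\end{equation}

\begin{lem}\label{bounds}
Let $T'\ge1$. If $n_0$ is large in terms of $T'$, then for all $n\ge n_0$
\begin{gather}
\int_0^{T'}\sup_y\|p_n\|_{\dot H^{1/2}_x}^2\,dt\le CT'\delta^2,\label{b1}\\
\sup_{t\le T'}\|u_n\|_{L^2(S_5)}^2+\int_0^{T'}\|\partial_xu_n\|_{L^2(S_5)}^2\,dt\le C,\label{b2}\\
\sup_{t\le T'}\|u_n\|_{L^4(S_5)}^2\le Cr_n^{-1/2},\label{b3}
\end{gather}
with $C$ independent of $T'$.
\end{lem}

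\begin{proof}
By Lemma \ref{L4}, $\|U\|_2+\|U\|_4\le C\delta$ on $[0,1]$. Let $\mathcal E=\|U\|_2^2+\|U\|_4^4$. For small $\delta$, the energy equality and \eqref{L4eq} give $\mathcal E'+\|U_x\|_2^2+Z^2\le C\delta^2$ on $[0,1]$. By convexity,
\[
\mathcal E(0)-\mathcal E(t)\le\int\Xi\cdot(U(0)-U(t)),\qquad\Xi=(2+4|U(0)|^2)U(0),
\]
and $\Xi$ also obeys \eqref{small}. The equation and Hardy's inequality $\|v/y\|_2\le2\|u_x\|_2$ give
\begin{align*}
\Bigl|\int\Xi\cdot U_t\Bigr|&\le\|\Xi_x\|_2(\|U_x\|_2+\|U\|_4^2)+\|y\Xi_y\|_4\|U\|_4\|v/y\|_2+\|\Xi\|_2\|\nabla p\|_2\\
&\le C\delta(\delta+\|U_x\|_2+Z).
\end{align*}
By Young's inequality, $\int_0^t(\|U_x\|_2^2+Z^2)\le C\delta^2t$. Hence
\begin{equation}\label{plin}
\int_0^t\|\nabla p\|_2^2\le C\delta^2t\qquad(t\le1).
\end{equation}
The norm of $\dot H^{1/2}(\R)$ is invariant under dilations, so \eqref{half} gives \eqref{b1}.

Let $r(h)=h^{1/k}$, and let $\bar e(h)$ be the quantity $e(h)$ of Lemma \ref{strip} for $a=0$ and $t=T'r(h)^2$. Here $\lambda=2$ and $e_0(h)\le Cr(h)$. If $t\le1$ and $n_0$ is large, \eqref{plin} gives $\Pi\le r(h)$. Therefore
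\[
\bar e(h)\le C_1r(h)+C\bigl(\bar e(2h)+r(h)\bigr)^{3/2}\qquad\text{if }T'r(h)^2\le1,
\]
with constants independent of $T'$. So there is $h_*=h_*(T')$ such that, for $h\le h_*$, the bound $\bar e\le2C_1r$ at $2h$ implies the same bound at $h$. For large $n_0$ this bound holds on $[h_*,2h_*]$, because $\bar e(h)\le C\delta^2/h$. Hence it holds for all $h\le h_*$. Taking $h=5h_n$ and rescaling gives \eqref{b2}.

Lemma \ref{Lq} with $q=4(k+1)$ gives $\|u_n\|_q\le C(r_nh_n)^{-1/q}=Cr_n^{-1/4}$. Interpolation with \eqref{b2} proves \eqref{b3}.
\end{proof}

Now set
\[
D_n(t,x,y)=\int_0^yu_n^2\,dy',\qquad V_n(y)=\cL D_n(y),
\]
and for $n\le m$ define $w_n$ and $d_n$ from these $V_n$ as in Definition \ref{chain}. A change of variables, and \eqref{b2} with $\|f^2\|_2\le C\|f\|_2^{3/2}\|f'\|_2^{1/2}$, give
\begin{equation}\label{Dn}
D_n(4\theta)=\cS D_{n+1}(4),\qquad\sup_{0\le y\le5}\|D_n(y)\|_{Q_{T'}}\le CT'^{1/4}.
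\end{equation}

\begin{lem}\label{layer}
Let $T'\ge1$. If $n_0$ is large in terms of $T'$, then for $n\ge n_0$ and $4\theta\le y\le4$,
\[
\Bigl\|D_n(y)-D_n(4\theta)-\int_{4\theta}^y\alpha^2(B-d_n)\,dy'\Bigr\|_{Q_{T'}}\le C(T')\delta,
\]
where the integral is omitted if $n>m$.
\end{lem}

\begin{proof}
We drop the index $n$, let $C$ depend on $T'$, and write $\|\cdot\|$ for the norm of $L^2((0,T')\times S_5)$. Note that $\eps^{1/2}\le\delta$.

\emph{The vertical velocity.} Apply $-\partial_x\int_0^y$ to \eqref{scaled} and use Duhamel's formula:
\[
\frac v\eps-V=\frac1\eps G_t*v(0)+\cL\int_0^yp\,dy'+\int_0^t\partial_xG_{t-\tau}*(uv)\,d\tau .
\]
On $S_5$ the function $v(0)$ is $O(\eps^{3/2})$ and is supported in a fixed bounded set, so the first term has norm $O(\eps^{1/2})$. The second has norm $O(\delta)$ by \eqref{Lbd} and \eqref{b1}. Since $\|\partial_xG_t\|_2=Ct^{-3/4}$ is integrable near $0$, the norm of the third is at most
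\[
C\|uv\|_{L^2_{t,y}L^1_x}\le C\|v\|_{L^2_tL^\infty_yL^2_x}\le C\|v\|^{1/2}\|u_x\|^{1/2}\le C\|v\|^{1/2}.
\]
We know that $\|v\|\le C\|u_x\|\le C$ and $\|V\|\le C$. The identity therefore gives first $\|v\|\le C\eps$, and then
\begin{equation}\label{vV}
\|v/\eps-V\|\le C\delta .
\end{equation}

\emph{The horizontal velocity.} Put $\bar u=0$ if $n>m$, and otherwise
\[
\bar u=\sqrt2\,\alpha(y)\Bigl[\re\bigl(e^{iN_0y}w\bigr)+\sum_{j=1}^J\varphi_j\cos N_jy\Bigr].
\]
By \eqref{kato}, $\bar u$ is bounded and obeys \eqref{b2}. Differentiate \eqref{weq} in $y$ and use $V_y=\cL(u^2)$ and $|w|\le1$. The energy estimate and \eqref{b3} give
\begin{equation}\label{wy}
\kappa(y):=\sup_{t\le T'}\|w_y\|_{L^2_x}\le C\|u(y)^2\|_{Q_{T'}},\qquad\|\kappa\|_{L^2(2,3)}\le C\eps^{-1/2}.
\end{equation}
The residual $\mathcal R=\bar u_t-\bar u_{xx}+\eps(u\bar u_x+v\bar u_y)$ is supported in $2<y<3$. Since $\eps N_0=g/\eps$ and $\eps N_j\le C\eps^{-1/2}$ for $j\ge1$,
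\[
\mathcal R=\sqrt2\,g\alpha\Bigl(\frac v\eps-V\Bigr)\re\bigl(ie^{iN_0y}w\bigr)+\eps\bigl[(u\bar u)_x-u_x\bar u\bigr]+O(\eps^{-1/2}|v|)+O(\eps|v||w_y|).
\]
We measure it in $L^2_{t,y}H^{-1}_x$. The first three terms are $O(\delta)$, $O(\eps)$ and $O(\eps^{1/2})$. As $L^1(\R)\subset H^{-1}(\R)$, the last is at most $C\eps\|v\|_{L^2_tL^\infty_yL^2_x}\|\kappa\|_{L^2}\le C\eps^{1/2}$. So $\mathcal R=O(\delta)$.

The difference $z=u-\bar u$ obeys \eqref{b2} and solves $z_t-z_{xx}+\eps(uz_x+vz_y)=-\eps p_x-\mathcal R$. Test this with $\chi(y)z$, where $0\le\chi\in C_c^\infty(3\theta,5)$ equals $1$ on $[4\theta,4]$. No other layer meets the support of $\chi$, so $\int\chi z(0)^2\le C\eps^3$. The terms $\eps\iint\chi'vz^2$ and $\eps\iint\chi p_xz$ are $O(\eps)$, by the estimates in the proof of Lemma \ref{strip}. Young's inequality and Gronwall's lemma give
\[
\sup_{t\le T'}\int\chi z^2+\int_0^{T'}\!\!\int\chi z_x^2\le C(\eps+\delta^2)\le C\delta^2 .
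\]
Since $u+\bar u$ is bounded in $L^2_{t,y}L^\infty_x$, it follows that $\|\int_{4\theta}^y(u^2-\bar u^2)\,dy'\|_{Q_{T'}}\le C\delta$.

\emph{Averaging.} For $n\le m$, the function $\bar u^2$ is the sum of $\alpha^2(|w|^2+\sum\varphi_j^2)=\alpha^2(B-d)$ and of finitely many terms $\re(Ae^{iNy})$. In each of these $N\ge\eps^{-3/2}$, and $A$ is a multiple of $\alpha^2$ times a product of two of the functions $w,\varphi_j$. Thus $\|A\|_{L^2_x}\le C$ and $\|A_y\|_{L^2_x}\le C(1+\kappa)$. By \eqref{wy} and an integration by parts in $y$, these terms contribute $O(\eps)$.
\end{proof}

\subsection{Passage to the limit and proof of non-uniqueness}

\begin{proof}[Proof of Theorem \ref{nonu}]
We first show that $(V_n)_{n_0\le n\le m}$ is a chain for all $m$ and $\mu$, if $n_0$ is large. Let $M\ge1$ and $T'=T\Lambda^{2M}$. Apply Lemma \ref{layer} and the identity in \eqref{Dn} to the layers $n,\dots,n+M-1$. The remainder $\cS^MD_{n+M}(4)$ has norm at most $C\theta^M\Lambda^{-3M/2}T'^{1/4}\le C\theta^M$ in $L^2(Q_T)$. The terms of $F_n$ with $j\ge M$ also have total norm at most $C\theta^M$. So for $y\in[2,3]$ there are numbers $c_j\in[0,1]$ with
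\[
\Bigl\|D_n(y)+F_n(y)-\sum_{j=0}^{M-1}c_j\cS^jB\Bigr\|_{Q_T}\le C\theta^M+C(M)\delta .
\]
By \eqref{Lbd} and Lemma \ref{flat},
\[
\sum_{j\ge0}\|\cL\cS^jB\|_{Q_T}\le T\sum_{j\ge0}(\theta\Lambda^{1/2})^j\|B_{xx}\|_{Q_\infty}\le\frac\eta2 .
\]
Choosing first $M$ and then $n_0$ large, we obtain $\|V_n(y)+\cL F_n(y)\|_{Q_T}\le\eta$, as required.

Given $T_0$, fix $n\ge n_0$ with $2r_n^2\le T_0$. The functional
\[
\mathcal J(U)=\int_{Q^*}\int_2^3u(r_n^2t,r_nx,h_ny)^2\,dy\,dx\,dt
\]
is continuous on $L^2_{\rm loc}$ and depends only on the restriction of $U$ to $[0,T_0]$. Let $\beta=\int_{Q^*}B$. By Lemma \ref{layer} we may assume $n_0$ so large, independently of $n$, that
\[
\Bigl|\mathcal J(U^{m,\mu})-\beta+\int_2^3\alpha^2\int_{Q^*}d_n\Bigr|\le\frac{\gamma^2}4\qquad(m\ge n).
\]
Since $|Q^*|=2$, Lemmas \ref{burn} and \ref{quiet} give
\[
\mathcal J(U^{m,0})\le\beta-\tfrac74\gamma^2,\qquad\mathcal J(U^{m,1})\ge\beta-\tfrac54\gamma^2\qquad\text{for all }m\ge n .
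\]
Let $b$ be any number between these two bounds. By continuity in $\mu$ there is $\mu_m$ with $\mathcal J(U^{m,\mu_m})=b$. By Theorem \ref{comp}, a subsequence of $U^{m,\mu_m}$ converges in $L^2_{\rm loc}$ to a weak solution with datum $U_0$, on which $\mathcal J$ equals $b$. Different values of $b$ give solutions that differ on $[0,T_0]$.
\end{proof}

\subsection{The endpoint}
If $u_0$ varies slowly with $\log|y|$, then near each height $u$ follows the Burgers equation. We exploit the fact that the Burgers flow has arbitrarily large Lipschitz constants in $L^2(\R)$.

\begin{proof}[Proof of Theorem \ref{infl}]
Let $K\ge1$ be large. Here $C$ denotes absolute constants.

(1) There are $t\in(0,1/K)$ and $f_0,f_1\in C_c^\infty(\R)$ such that
\begin{equation}\label{burg}
0<d:=\|f_1-f_0\|_2\le1,\qquad\|a[f_1](t)-a[f_0](t)\|_2\ge Kd .
\end{equation}
Indeed, let $\beta\ge0$ be smooth, even, nonzero and supported in $\{1\le|x|\le2\}$. Let $\omega\in C_c^\infty(\R)$ be odd and equal to $1$ on $[1,2]$. Put $\Theta=1+R\beta$ and $f^\tau=-2\Theta'/\Theta-2\tau\omega'$. The Cole--Hopf formula gives $a[f^\tau](t)=-2\partial_x\log G_t*(\Theta e^{\tau\omega})$. Its derivative at $\tau=0$ is $-2\Gamma'$, where $\Gamma=G_t*(\Theta\omega)/G_t*\Theta$. We have $\Gamma(0)=0$ and
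\[
\lim_{R\to\infty}\Gamma(2t)=\frac{\int_1^2\beta(z)e^{-z^2/4t}\sinh z\,dz}{\int_1^2\beta(z)e^{-z^2/4t}\cosh z\,dz}\ge\tanh1>\frac12 .
\]
So $\|\Gamma'\|_2\ge(8t)^{-1/2}$ for large $R$. Take $t$ small, then $R$ large, then $\tau$ small, and set $f_0=f^0$, $f_1=f^\tau$.

(2) Let $\ell\ge K(1+\|f_0\|_2^2)$, and choose an even integer $M$ with $1/K\le Md^2/\ell\le3/K$. Define a smooth path $f(\sigma)$, $\sigma\in\R$, in the triangle with vertices $0,f_0,f_1$ as follows. It vanishes for $\sigma\le0$, goes to $f_0$, makes $M$ trips between $f_0$ and $f_1$, and returns to $0$, where it stays. Each of these $M+2$ moves occupies an interval of length $\ell$ and follows the same rescaled transition function. Then
\[
\int\bigl(\|f'\|_2^2+\|f''\|_2^2\bigr)d\sigma\le C(Md^2+\|f_0\|_2^2)/\ell\le C/K .
\]
For $0<h_0<1$ let $\sigma(y)=\log(h_0/|y|)$ and $U_0=(\partial_y,-\partial_x)[yf(\sigma(y))]\in C_c^\infty$. This field is symmetric, and $u_0=(f-f')(\sigma(y))$. The seminorm
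\[
[u]^2=\iint\frac{\|u(\cdot,y)-u(\cdot,y')\|_2^2}{|y-y'|^2}\,dy\,dy'
\]
is a constant multiple of $\int|\xi_2||\hat u|^2$. For $y,y'>0$ we have $dy\,dy'/|y-y'|^2=d\sigma\,d\sigma'/(4\sinh^2\frac{\sigma-\sigma'}2)$. As $u_0$ is even, $[u_0]^2\le C\int\|f'-f''\|_2^2\,d\sigma\le C/K$. When $h_0\to0$, the norms $\|U_0\|_{1,0}$, $\|v_0\|_{H^1}$ and $\|U_0\|_4$ tend to $0$. So $\|U_0\|_{H^{1/2}}^2\le C/K$ for small $h_0$. By Lemma \ref{L4}, the quantity $\Pi$ of Lemma \ref{strip} also tends to $0$.

(3) Let $\bar e(h)$ be the quantity $e(h)$ of Lemma \ref{strip} for $a=a[f(\sigma(h))]$. On the triangle, $\partial_xa[f]$ is uniformly bounded up to time $t$, which fixes $\lambda$. Also $f\mapsto a[f]$ is Lipschitz from the triangle to $L^\infty(0,t;L^2)\cap L^2(0,t;H^1)$. Since $\|f'\|_2=O(1/\ell)$, the term $e_0(\lambda h)$ is $O(\ell^{-2})$, and replacing $a[f(\sigma(h))]$ by $a[f(\sigma(\lambda h))]$ changes $e(\lambda h)^{1/2}$ by $O(1/\ell)$. Hence
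\[
\bar e(h)\le C'\bigl(\ell^{-2}+\Pi^{3/2}+\bar e(\lambda h)^{3/2}\bigr),
\]
where $C'$ depends only on $t,f_0,f_1$. For $h\ge1$ we have $a=0$ and $\bar e(h)\le2\|U_0\|_2^2$. Take $\ell$ large and then $h_0$ small. Induction from $\lambda h$ to $h$ gives $\bar e(h)\le3C'\ell^{-2}\le(Kd/4)^2$ for all $h>0$.

Let $A(\sigma)=h^{-1}\int_0^hu(t,\cdot,y)\,dy$ with $h=h_0e^{-\sigma}$. Then $\|A(\sigma)-a[f(\sigma)](t)\|_2\le Kd/4$. By \eqref{burg}, $A$ changes by at least $Kd/2$ during each of the $M$ trips. Since $A'=A-u(t,\cdot,h)$, the Cauchy--Schwarz inequality yields
\[
\frac K4\le\frac{MK^2d^2}{4\ell}\le\int\|A'\|_2^2\,d\sigma\le\int_0^\infty\!\!\int_0^h\frac{\|u(t,\cdot,y)-u(t,\cdot,h)\|_2^2}{h^2}\,dy\,dh\le[u(t)]^2 .
\]
As $K$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
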